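\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\Fix{\operatorname{Fix}}
\def\Cat{\operatorname{Cat}}
\def\Red{\operatorname{Red}}
\def\Sym{\operatorname{Sym}}
\def\C{\mathbb C}
\def\cE{\mathcal E}
\def\ep{\varepsilon}
\def\la{\lambda}

\begin{document}

\title[Cyclic sieving for quasi-Coxeter elements]
{Cyclic sieving for generalised non-crossing partitions associated with
quasi-Coxeter elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Fu\ss--Catalan formula and both cyclic sieving phenomena for
generalised non-crossing partitions from Coxeter elements to the
quasi-Coxeter elements of Weyl groups. Exactly one class, $E_8(a_8)$, has to
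be excluded. The degrees of the group are replaced by the degrees of the
coordinate ring of a Hurwitz space, which we show to be a polynomial ring.
Our construction also attaches an algebraic Frobenius manifold to every
quasi-Coxeter class of every irreducible finite Coxeter group. This is the
existence part of a conjecture of Dubrovin.
\end{abstract}

\maketitle

\section{Introduction}

Armstrong's {\it generalised non-crossing partitions} \cite{Ar} are the
length-additive factorisations of a Coxeter element into $m+1$ factors. They
are counted by $\prod_i(mh+d_i)/d_i$, where the $d_i$ are the degrees of the
reflection group and $h$ is its Coxeter number. Armstrong, and Bessis and
Reiner \cite{BR}, conjectured that the $q$-analogue of this product exhibits
{\it cyclic sieving} \cite{RSW} for two natural rotations. Krattenthaler and
M\"uller \cite{KM} completed the proof by reducing the exceptional types to a
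finite computation. The product has also been approached through Cherednik
algebras \cite{GG} and Hecke algebra traces \cite{GLTW,Mi}. In all this work
the element being factorised is a Coxeter element or a power of one, and the
numbers in the product come from invariant theory.

One would like to know what is really responsible for these phenomena. A
natural test is provided by the {\it quasi-Coxeter elements}, the products of
$n$ reflections which generate a group of rank $n$. They share with Coxeter
elements the transitivity of the Hurwitz action \cite{BGRW}, but their
intervals in the absolute order need not be lattices \cite{BNR}, and invariant
theory attaches no degrees to them. The maximal chains of these intervals were
counted by Voigt \cite{Vo} and Kluitmann \cite{Kl}, and the answers have only
small prime factors. Douvropoulos, Lewis and Morales \cite{DLM} relate this,
for regular elements, to a conjecture of Dubrovin on algebraic Frobenius
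manifolds. In type $D$ the intervals are close to posets of annular
non-crossing partitions, for which see \cite{GNO}. We know of no earlier
product formula for the size of these intervals in the exceptional types.

The purpose of this article is to show that the Fu\ss--Catalan formula and
both sieving theorems hold for every quasi-Coxeter element of an irreducible
Weyl group, apart from the class $E_8(a_8)$ (Theorem~\ref{thm:main}). For
instance, an element of type $E_7(a_4)$ has $(m+1)(3m+1)^6$ generalised
non-crossing partitions. The reason is an analogue of the
Chevalley--Shephard--Todd theorem: the Hurwitz space of the element is an
affine space (Theorem~\ref{thm:poly}). For a Coxeter element this space is the
orbit space of the group, by work of Looijenga \cite{Lo}, Deligne \cite{De}
and Bessis \cite{Be}. The functions which we construct on the Hurwitz space
also yield the algebraic Frobenius manifolds predicted by Dubrovin
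(Theorem~\ref{thm:frob}).

Several ingredients come from elsewhere. Deriving cyclic sieving from a finite
scheme with a group action follows \cite{ARR,Do}. The vector fields of
Section~\ref{sec:hur} are the powers of the Euler field of an $F$-manifold
\cite{He}. The formulae of Section~\ref{sec:aux1} are modelled on those for
semisimple Frobenius manifolds \cite{Du} and Okubo systems \cite{KMS}, and
Section~\ref{sec:aux2} uses the linear algebra of hypergeometric groups
\cite{BH}. Our proof of Theorem~\ref{thm:poly} takes the published numbers of
maximal chains as input and ends with a table that can be checked by hand. It
does not cover the non-Coxeter classes of $H_3$ and $H_4$, or non-real groups.

The paper is organised as follows. Section~\ref{sec:prel} collects known
facts, and Section~\ref{sec:siev} states the sieving theorem. In
Section~\ref{sec:hur} we reduce it to the polynomiality of a ring.
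Section~\ref{sec:aux1} constructs elements of this ring, and
Section~\ref{sec:aux2} gives an inductive criterion for their independence.
The verification is completed in Section~\ref{sec:cases}.
Section~\ref{sec:frob} treats Frobenius manifolds.

\section{Preliminaries}\label{sec:prel}

Let $W$ be a finite real reflection group of rank $n$, acting on the
complexified reflection representation $V\cong\C^n$. We fix an invariant
inner product on the real form, and write $(\,,)$ for its bilinear extension
and $\|\cdot\|$ for the Hermitian norm. The {\it absolute length\/} $\ell_T(w)$
is the least number of reflections with product $w$. It equals the codimension
of $\Fix(w)$ \cite{Ca}. We write $u\le_Tw$ if
$\ell_T(u)+\ell_T(u^{-1}w)=\ell_T(w)$, and $\Red(w)$ for the set of shortest
reflection factorisations of $w$. The braid group acts on $\Red(w)$ by Hurwitz
moves $(s,t)\mapsto(sts,s)$ on adjacent factors.

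An element $g$ is {\it quasi-Coxeter} if it is a product of $n$ reflections
which generate $W$.

\begin{proposition}[\cite{BGRW}]\label{prop:hur}
Let $g$ be quasi-Coxeter and $w\le_Tg$. Then the Hurwitz action on $\Red(w)$
is transitive, and $w$ is a quasi-Coxeter element of the parabolic subgroup
fixing $\Fix(w)$ pointwise.
\end{proposition}

Throughout, $d$ is the order of $g$. Since $g$ has no fixed vector, we may
write $g=e^{2\pi iB}$, where $B$ has eigenvalues
$0<\mu_1\le\dots\le\mu_n<1$. We call these the {\it exponents} of $g$.
Eigenvectors with exponents $\mu$ and $\tilde\mu$ are orthogonal for $(\,,)$
unless $\mu+\tilde\mu=1$. Hence
\begin{equation}\label{eq:pair}
(\la^Bv,\la^B\tilde v)=\la\,(v,\tilde v)\qquad(v,\tilde v\in V).
\end{equation}

In an irreducible Weyl group, the quasi-Coxeter classes are the following
\cite{Ca,BGRW}:
\begin{enumerate}
\item[---] the Coxeter class;
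\item[---] in type $D_n$, the classes $D(a,b)$ of products of two negative
cycles of lengths $a$ and $b$, where $a+b=n$;
\item[---] the classes of Table~\ref{tab:1}, in Carter's notation;
\item[---] the class $E_8(a_8)$, which has order $6$.
\end{enumerate}

\begin{proposition}[\cite{De,Vo,Kl}; see \cite{DLM} for the complete list]
\label{prop:red}
The number $|\Red(g)|$ is $n!\,h^n/|W|$ for a Coxeter element of an
irreducible group,
$$\frac{2\,(n-1)!\,a^ab^b}{(a-1)!\,(b-1)!}$$
for $D(a,b)$, and $2^7\,3^9\,5^2\,7$ for $E_8(a_8)$. For the other classes
it is given in Table~\ref{tab:2}.
\end{proposition}

\section{Cyclic sieving}\label{sec:siev}

For a quasi-Coxeter element $g$ and $m\ge1$, let
$$NC^m(g)=\Big\{(w_0;w_1,\dots,w_m):w_0w_1\cdots w_m=g,\
\sum_j\ell_T(w_j)=n\Big\}.$$
With $\bar w=gw_mg^{-1}$, define permutations of this set by
\begin{align*}
\phi(w_0;w_1,\dots,w_m)&=(\bar ww_0\bar w^{-1};\bar w,w_1,\dots,w_{m-1}),\\
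\psi(w_0;w_1,\dots,w_m)&=(\bar w;w_0,\dots,w_{m-1}).
\end{align*}
For a Coxeter element these are the two maps of \cite{KM}. Both $\phi^{md}$
and $\psi^{(m+1)d}$ are the identity.

We define the {\it degrees} $d_1,\dots,d_n$ of $g$ as follows. For a Coxeter
element they are the degrees of $W$. For $D(a,b)$, where
$d=2\operatorname{lcm}(a,b)$, they are $d$ times the numbers
\begin{equation}\label{eq:D}
\frac1a,\dots,\frac{a-1}a,\qquad\frac1b,\dots,\frac{b-1}b,\qquad
\frac{a+b}{2ab},\qquad1.
\end{equation}
For the exceptional classes they are listed in Table~\ref{tab:1}. Put
$$\Cat^m(g;q)=\prod_{i=1}^n\frac{1-q^{md+d_i}}{1-q^{d_i}}.$$

\begin{table}[ht]\small
\begin{tabular}{l|r|l|l|r}
$g$&$d$&$d\mu_1,\dots,d\mu_n$&$d_1,\dots,d_n$&$|NC^1(g)|$\\\hline
$F_4(a_1)$&6&1,1,5,5&2,2,2,6&128\\
$E_6(a_1)$&9&1,2,4,5,7,8&2,3,4,5,6,9&1001\\
$E_6(a_2)$&6&1,1,2,4,5,5&2,2,2,3,3,6&1152\\
$E_7(a_1)$&14&1,3,5,7,9,11,13&2,4,6,6,8,10,14&5280\\
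$E_7(a_2)$&12&1,2,5,6,7,10,11&2,3,4,6,7,8,12&5700\\
$E_7(a_3)$&30&3,5,9,15,21,25,27&6,8,10,12,14,18,30&6688\\
$E_7(a_4)$&6&1,1,1,3,5,5,5&2,2,2,2,2,2,6&8192\\
$E_8(a_1)$&24&1,5,7,11,13,17,19,23&2,6,8,10,12,14,18,24&33592\\
$E_8(a_2)$&20&1,3,7,9,11,13,17,19&2,4,6,8,10,12,14,20&38896\\
$E_8(a_3)$&12&1,1,5,5,7,7,11,11&2,2,2,6,6,6,8,12&46305\\
$E_8(a_4)$&18&1,3,5,7,11,13,15,17&2,4,6,6,8,8,12,18&46475\\
$E_8(a_5)$&15&1,2,4,7,8,11,13,14&2,3,4,5,6,8,9,15&52003\\
$E_8(a_6)$&10&1,1,3,3,7,7,9,9&2,2,2,4,4,4,4,10&64827\\
$E_8(a_7)$&12&1,2,2,5,7,10,10,11&2,3,3,4,4,4,6,12&67200
\end{tabular}
\medskip
\caption{Exponents and degrees.}\label{tab:1}
\end{table}

\begin{theorem}\label{thm:main}
Let $g$ be a quasi-Coxeter element of an irreducible Weyl group, not of type
$E_8(a_8)$, and let $m\ge1$. Then $\Cat^m(g;q)$ is a polynomial with
non-negative integer coefficients, and for all integers $k$,
\begin{align*}
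|\Fix_{NC^m(g)}(\phi^k)|&=\Cat^m\big(g;e^{2\pi ik/(md)}\big),\\
|\Fix_{NC^m(g)}(\psi^k)|&=\Cat^m\big(g;e^{2\pi ik/((m+1)d)}\big).
\end{align*}
In particular,
\begin{equation}\label{eq:count}
|NC^m(g)|=\prod_{i=1}^n\frac{md+d_i}{d_i}.
\end{equation}
\end{theorem}

\begin{remark}
(1) The left-hand side of \eqref{eq:count} is the zeta polynomial of the
interval $[1,g]$, evaluated at $m+1$. Setting $m=-2$, we find that the
M\"obius invariant of the interval is $(-1)^n\prod_i(2d-d_i)/d_i$.

(2) The exception is genuine. Comparing leading coefficients in
\eqref{eq:count} gives $d_1\cdots d_n=n!\,d^n/|\Red(g)|$. For $E_8(a_8)$ this
number is $768/5$, so \eqref{eq:count} fails for every choice of integers
$d_i$. We have not determined the zeta polynomial of this class.
\end{remark}

\section{The Hurwitz space}\label{sec:hur}

Let $\Sym^n$ be the affine space of effective divisors $D=[u_1]+\dots+[u_n]$
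on $\C$. The Hurwitz action on $\Red(g)$ defines a connected covering
$H_g^\circ$ of the set of divisors without multiple points. Let
$H_g\to\Sym^n$ be its extension to a finite map from a normal variety, and let
$R_g$ be the coordinate ring of $H_g$. On $H_g^\circ$ the $u_a$ are local
coordinates, and we write $\partial_a=\partial/\partial u_a$.

The points of $H_g$ over $D$ are the orbits on $\Red(g)$ of the local braid
group at $D$, which is a product of braid groups, one for each point of $D$.
By Proposition~\ref{prop:hur}, such an orbit is determined by the
corresponding partial products. Thus a point of $H_g$ is a pair $x=(D,\rho)$,
where $\rho$ is a homomorphism from $\pi_1(\C\setminus D)$ to $W$, with base
point far out on the positive real axis, such that
\begin{enumerate}
\item[---] a large anticlockwise circle is mapped to $g$;
\item[---] a small loop around $z$ is mapped to an element $w_z$ whose
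absolute length is the multiplicity of $z$ in $D$.
\end{enumerate}
There is a single point over $n[0]$, which we call the {\it vertex}. The germ
of $H_g$ at $x$ is the product, over the points $z$ of $D$, of the germs of
the spaces $H_{w_z}$ at their vertices, translated by $z$.

The dilations $\la\mapsto e^s\la$ lift to an action of the additive group
$\C$ on $H_g$. The element $s=2\pi i$ acts as conjugation by $g^{\pm1}$. We
obtain a grading of $R_g$ by {\it weights} in $\frac1d\mathbb Z_{\ge0}$, in
which the $k$-th elementary symmetric function of the $u_a$ has weight $k$,
and only the constants have weight $0$. Every homogeneous holomorphic function
on $H_g$ lies in $R_g$.

\begin{theorem}\label{thm:poly}
For $g$ as in Theorem~\ref{thm:main}, the ring $R_g$ is a polynomial ring in
homogeneous generators $x_1,\dots,x_n$ of weights $d_1/d,\dots,d_n/d$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:poly}]
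For a polynomial $P$, let $L_P=\sum_aP(u_a)\partial_a$. Its local flow on
$\Sym^n$ preserves multiplicities, so it lifts to $H_g$. Thus $L_P$ is a
derivation of $R_g$. The derivation $L_k=L_{\la^k}$ raises weights by $k-1$,
and $L_1$ multiplies a homogeneous function by its weight.

We determine the zeros of $L_P$. Let $x=(D,\rho)$. Since $H_g$ is smooth at
$x$, each factor $H_{w_z}$ is smooth at its vertex. On this factor, $L_P$ is
$\sum_kc_kL_k$, where $P(\la)=\sum_kc_k(\la-z)^k$. At the vertex, $L_k$
vanishes for $k\ge1$, whereas $L_0$ does not, because $L_0(\sum_au_a)$ is a
non-zero constant. If $c_0=0$, then the linear part of $L_P$ on the graded
cotangent space is $c_1$ times the weight, plus an operator which strictly
raises weights. Consequently, $L_P$ vanishes at $x$ if and only if $P$
vanishes at all points of $D$, and this zero is non-degenerate if $P$ has
simple roots.

For $P=\la^{m+1}$ the only zero is the vertex. Therefore the polynomials
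$L_{m+1}x_i$, of weights $m+d_i/d$, form a regular sequence. The quotient $Q$
of $R_g$ by this sequence has Hilbert series $\Cat^m(g;q)$, with $q$ recording
$d$ times the weight. This proves the first assertion.

Now let $P=\la^{m+1}-\la$. The polynomials $L_Px_i$ define a reduced finite
set $Z$, consisting of all $(D,\rho)$ with $D$ supported on the roots of $P$.
Put $z_0=0$ and $z_j=e^{-2\pi ij/m}$ for $1\le j\le m$. Join the base point to
$z_j$ by moving clockwise along a large circle through the angle $2\pi j/m$
and then radially inwards; for $z_0$, use a small positive angle. The
resulting loops multiply to the large anticlockwise circle, so their images
$w_0,\dots,w_m$ identify $Z$ with $NC^m(g)$. The dilation with $s=-2\pi i/m$
moves $w_j$ from $z_j$ to $z_{j+1}$ for $1\le j<m$. It moves $w_m$ to $z_1$
along a path with one extra clockwise turn, which produces $gw_mg^{-1}$. It
therefore acts on $Z$ as $\phi$.

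The leading forms of the $L_Px_i$ are the regular sequence above. Hence the
ring of functions on $Z$, filtered by weight, has associated graded ring $Q$,
compatibly with this dilation. The trace of $\phi^k$ on the former is the
number of its fixed points. Its trace on $Q$ is
$\Cat^m(g;e^{\pm2\pi ik/(md)})$, and the sign is immaterial since the value is
real.

For $\psi$, argue in the same way with $P=\la^{m+1}-1$, the points
$z_j=e^{-2\pi ij/(m+1)}$ for $0\le j\le m$, and $s=-2\pi i/(m+1)$.
\end{proof}

\section{Auxiliary results I}\label{sec:aux1}

In this section, $g$ is a quasi-Coxeter element of any finite real reflection
group. The first lemma reduces Theorem~\ref{thm:poly} to finding independent
functions of small weight. The remaining lemmas provide the candidates.

\begin{lemma}\label{lem:vol}
Let $f_1,\dots,f_n\in R_g$ be algebraically independent and homogeneous, of
weights $\omega_1,\dots,\omega_n$. Then
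$\omega_1\cdots\omega_n\ge n!/|\Red(g)|$. If equality holds, then
$R_g=\C[f_1,\dots,f_n]$.
\end{lemma}

\begin{proof}
Let $A=\C[f_1,\dots,f_n]$. The dimensions of the parts of weight at most $t$
in $A$ and in $R_g$ are asymptotic to
\begin{equation}\label{eq:growth}
\frac{t^n}{n!}\cdot\frac1{\omega_1\cdots\omega_n}\qquad\text{and}\qquad
\frac{t^n}{n!}\cdot\frac{|\Red(g)|}{n!},
\end{equation}
because $R_g$ is a finite module of rank $|\Red(g)|$ over the symmetric
polynomials. This gives the inequality.

Let $f\in R_g\setminus A$ be homogeneous. We show that the inequality is then
strict. If $f$ is not in the fraction field of $A$, this follows from
$A\oplus Af\subset R_g$. Otherwise $f$ has a pole along a homogeneous prime
element $\pi$ of $A$. Choose homogeneous $a_\nu\in A$ whose residues form a
basis of $A/(\pi)$. By comparing pole orders, we see that the elements
$a_\nu f^k$ with $k\ge1$ are linearly independent modulo $A$. For large $t$,
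at least $ct^n$ of them have weight at most $t$, with $c>0$.
\end{proof}

Fix $x=(D,\rho)\in H_g$. A multivalued holomorphic function $y$ from
$\C\setminus D$ to $V$ is {\it equivariant\/} if its continuation along any
loop $\gamma$ is $\rho(\gamma)y$. Then $\|y\|$ is single-valued and
subharmonic, and the maximum principle shows:
\begin{equation}\label{eq:max}
\text{a bounded equivariant function which tends to $0$ at $\infty$ is zero.}
\end{equation}
Let $\cE_x$ be the sheaf on $\mathbb P^1$ of locally defined equivariant
functions which are bounded near the points of $D$ and are $o(|\la|)$ near
$\infty$.

\begin{lemma}\label{lem:sol}
The sheaf $\cE_x$ is a trivial vector bundle of rank $n$. For each $v\in V$
it has a unique global section of the form
$$y_v(\la)=\la^B\big(v+\la^{-1}Nv+O(\la^{-2})\big)\qquad(\la\to\infty),$$
where $N=N(x)\in\operatorname{End}(V)$. The function $y_v$ depends
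continuously on $x\in H_g$, locally uniformly away from $D$, and
holomorphically on $x\in H_g^\circ$.
\end{lemma}

\begin{proof}
Near a point $z$ of $D$, a basis of $\cE_x$ is given by the functions
$(\la-z)^\nu e$, where $e$ runs through an eigenbasis of $w_z$ and
$e^{2\pi i\nu}$, with $0\le\nu<1$, is the eigenvalue. Since $w_z$ is real and
orthogonal, the sum of these $\nu$ is $\ell_T(w_z)/2$. Near $\infty$, a basis
is given by the $\la^Bv$, with $v$ in a basis of $V$. Hence
$$\deg\cE_x=\sum_j\mu_j-\sum_z\ell_T(w_z)/2=0.$$
By \eqref{eq:max}, $\cE_x(-\infty)$ has no sections. So $\cE_x$ is a sum of
line bundles of degrees at most $0$, and it must be trivial. Evaluation at
$\infty$ gives the $y_v$. Over $H_g^\circ$ the local bases vary
holomorphically, and therefore so do the $y_v$.

Let $x_k\to x$, and fix a circle enclosing all branch points. Let $m_k$ be the
larger of $1$ and the maximum of $\|y_v(x_k)\|$ on this circle. By the maximum
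principle, $y_v(x_k)/m_k$ is bounded by $1$ inside the circle, and outside it
differs from $\la^Bv/m_k$ by a uniformly bounded function. Every subsequence
thus has a further subsequence which converges to a section of $\cE_x$ with
leading coefficient $\lim v/m_k$. If $m_k$ were unbounded, we would obtain a
non-zero section with leading coefficient $0$. Hence $m_k$ is bounded, and
$y_v(x_k)\to y_v(x)$.
\end{proof}

Let $v,\tilde v$ be eigenvectors of $g$ with exponents $\mu,\tilde\mu$, and put
$$F(v,\tilde v)=-4\tilde\mu\,(Nv,\tilde v).$$
This function is continuous on $H_g$ and holomorphic on $H_g^\circ$, so it is
holomorphic on $H_g$ by normality. The dilation by $e^s$ replaces $y_v(\la)$
by $e^{s\mu}y_v(e^{-s}\la)$. It follows that $F(v,\tilde v)$ is an element of
$R_g$ of weight $\mu+\tilde\mu$. Given an eigenbasis $v_1,\dots,v_n$ with
exponents $\mu_1,\dots,\mu_n$, we write $F_{ij}=F(v_i,v_j)$.

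For $x\in H_g^\circ$, fix a branch of the $y_v$ near $u_a$, and let $\beta_a$
be a unit root of the local monodromy. Define a linear form $p_a$ on $V$ by
$$(y_v,\beta_a)=p_a(v)(\la-u_a)^{1/2}\big(1+O(\la-u_a)\big)$$
if the term in $(\la-u_a)^{1/2}$ is present, and by $p_a(v)=0$ otherwise. The
component of $y_v$ orthogonal to $\beta_a$ is holomorphic at $u_a$. The form
$p_a$ is well defined up to sign.

\begin{lemma}\label{lem:dF}
On $H_g^\circ$ we have
\begin{align}
dF(v,\tilde v)&=\sum_ap_a(v)p_a(\tilde v)\,du_a,\label{eq:dF}\\
\sum_ap_a(v)p_a(\tilde v)&=4\mu\tilde\mu\,(v,\tilde v).\label{eq:orth}
\end{align}
If $W$ is irreducible and $v\ne0$, then $p_a(v)$ does not vanish identically
on any open set.
\end{lemma}

\begin{proof}
A prime denotes $d/d\la$. The function $(\partial_ay_v,y_{\tilde v}')$ is
rational in $\la$. Its only finite pole is $u_a$, with residue
$-\frac14p_a(v)p_a(\tilde v)$. By \eqref{eq:pair}, it equals
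$\tilde\mu(\partial_aNv,\tilde v)\la^{-1}+O(\la^{-2})$ at infinity. This gives
\eqref{eq:dF}. Similarly, $(y_v',y_{\tilde v}')$ has residue
$\frac14p_a(v)p_a(\tilde v)$ at each $u_a$ and equals
$\mu\tilde\mu(v,\tilde v)\la^{-1}+O(\la^{-2})$ at infinity. This gives
\eqref{eq:orth}.

Suppose that $p_a(v)=0$ on an open set. There $\partial_ay_v$ is bounded, so
it is zero by \eqref{eq:max}. The function $(y_v,\beta_a)^2$ is then
holomorphic in $\la$ near $u_a$, does not depend on $u_a$, and vanishes at
$\la=u_a$. Hence it is zero. By analytic continuation, $y_v$ is orthogonal to
the whole orbit $W\beta_a$. This orbit spans $V$, so $v=0$.
\end{proof}

\section{Auxiliary results II}\label{sec:aux2}

Let $S$ be a set of $n-1$ unordered pairs $ij$ of indices, where $i=j$ is
allowed. We say that $S$ is {\it tight\/} for $g$ if $\mu_i+\mu_j<1$ for all
$ij\in S$ and
$$\prod_{ij\in S}(\mu_i+\mu_j)=\frac{n!}{|\Red(g)|}.$$
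It is {\it saturated\/} if $ij\in S$, $\mu_{i'}=\mu_i$ and $\mu_{j'}=\mu_j$
imply $i'j'\in S$. In that case the span of the $F_{ij}$ with $ij\in S$ does
not depend on the eigenbasis. We call $S$ {\it good\/} if it is tight and
saturated and these $F_{ij}$ are algebraically independent.

Now let $g=g't$, where $t$ is a reflection and $\ell_T(g')=n-1$. We regard
$g'$ as a quasi-Coxeter element of its parabolic subgroup, with exponents
$\mu'_1\le\dots\le\mu'_{n-1}$. In this section, primes mark objects attached
to $g'$. An index $j$ is {\it stationary} if $\mu_j=\mu'_j$.

\begin{lemma}\label{lem:step}
Let $S'$ be good for $g'$, and let $S=S'\cup\{kl\}$ be tight for $g$. Let
$r\le n-1$ be the largest index occurring in $S$. Assume the following.
\begin{enumerate}
\item[(a)] The numbers $\mu_j,\mu'_j$, for non-stationary $j\le r$, are
pairwise distinct. Each such $\mu_j$ has larger multiplicity as an exponent of
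$g$ than of $g'$, and each such $\mu'_j$ has larger multiplicity as an
exponent of $g'$ than of $g$.
\item[(b)] Neither $k$ nor $l$ is stationary.
\item[(c)] For all $ij\in S'$ we have $\mu'_i+\mu'_j\le\mu'_k+\mu'_l$, and if
equality holds then $i$ or $j$ is stationary.
\end{enumerate}
Then $R_g$ is a polynomial ring with generators of weights $1$ and
$\mu_i+\mu_j$, $ij\in S$. If $S$ is saturated, then it is good for $g$.
\end{lemma}

\begin{proof}
{\sc Step 1: eigenvectors.} Let $\beta$ be a root of $t$. Let $V^\circ$ be the
span of the eigenvectors of $g$ fixed by $t$, and $V^h$ its Hermitian
orthogonal complement. Both spaces are stable under $g$, $g'$ and $t$. No
eigenvector of $g$ or of $g'$ in $V^h$ is orthogonal to $\beta$, so both have
simple spectrum on $V^h$. These two spectra are disjoint. Indeed, suppose that
$gv=\zeta v$ and $g'v'=\zeta v'$. Then $(\zeta-g')v=(g-g')v$ is Hermitian
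orthogonal to $v'$, and it is a multiple of $(v,\beta)\,g'\beta$. Hence $v$ or
$v'$ is orthogonal to $\beta$.

By (a), we can therefore choose eigenbases $v_1,\dots,v_n$ for $g$ and
$v'_1,\dots,v'_{n-1}$ for $g'$, all of whose vectors lie in $V^\circ$ or
$V^h$, with the following property. For $j\le r$, we have
$v_j=v'_j\in V^\circ$ if $j$ is stationary, and $v_j,v'_j\in V^h$ otherwise.
Let $v'_0$ span $\Fix(g')$.

\smallskip
{\sc Step 2: a degeneration.} Choose $x'\in H_{g'}^\circ$, with branch points
$u'_a$, at which the $dF'_{ij}$, $ij\in S'$, are linearly independent. For
small $\ep\ge0$, let $x_\ep\in H_g$ have the branch points $u_a=\ep u'_a$,
$a<n$, with the monodromy of $x'$, and the branch point $u_n=1$ with monodromy
$t$. Apply Lemma~\ref{lem:sol} to $g'$ and the dilate of $x'$ by $\ep$. It
shows that, for $|\la|<1$,
$$y_v(\la)=h_0(\la;v)\,v'_0+\sum_{c=1}^{n-1}h_c(\la;v)\,Y_c(\la),$$
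where the $h_c$ are holomorphic in $\la$, and where
$Y_c(\la)=\ep^{\mu'_c}y_{v'_c}(x';\la/\ep)$ for $\ep>0$ and
$Y_c(\la)=\la^{\mu'_c}v'_c$ for $\ep=0$. By continuity on the circle
$|\la|=\frac12$, the $h_c$ converge uniformly on the enclosed disc as
$\ep\to0$. The form $p_n$ converges as well. For $a<n$ and $\ep>0$,
\begin{equation}\label{eq:pa}
p_a(v)=\sum_{c=1}^{n-1}h_c(\ep u'_a;v)\,\ep^{\mu'_c-1/2}\,p'_a(v'_c).
\end{equation}

\smallskip
{\sc Step 3: the point $x_0$.} Let $\ep=0$, and let $v$ be an eigenvector of
$g$ with exponent $\mu$. If $v\in V^\circ$, then $y_v=\la^\mu v$ and
$p_n(v)=0$. If $v\in V^h$, then $y_v$ takes values in $V^h$. In this case
consider $\xi_v=\la\,dy_v/d\la-\mu y_v$. It tends to $0$ at $\infty$ and is
bounded near $0$, and at $1$ its only unbounded term is
$\frac12p_n(v)(\la-1)^{-1/2}\beta_n$. If $p_n(v)$ were zero, \eqref{eq:max}
would give $y_v=\la^\mu v$, and so $tv=v$, which is false. Thus $p_n(v)\ne0$,
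and \eqref{eq:max} shows that $\xi_v/p_n(v)$ does not depend on $v$. Comparing
coefficients at $0$, we obtain constants $\alpha_c$ with
\begin{equation}\label{eq:cauchy}
h_c(0;v)=\frac{\alpha_c\,p_n(v)}{\mu'_c-\mu}\qquad(v,v'_c\in V^h).
\end{equation}
Here $\alpha_c\ne0$, because the $y_v$ generate the fibre of $\cE_{x_0}$
at $0$.

So, for each $j\le r$, the matrix $(h_c(0;v_i))_{1\le c,i\le j}$ is the direct
sum of an identity matrix, on the stationary indices, and a Cauchy matrix with
rescaled rows and columns. It is invertible.

\smallskip
{\sc Step 4: asymptotics.} For small $\ep\geq 0$ and $j\le r$, Step~3 gives
unique vectors $\tilde v_j=v_j+\sum_{i<j}\kappa_{ij}v_i$ with
$h_c(0;\tilde v_j)=0$ for $1\le c<j$. They converge as $\ep\to0$, and
$h_j(0;\tilde v_j)$ has a limit $\eta_j\ne0$. For $\ep=0$, we have
$\tilde v_j=v_j$ if $j$ is stationary and $\tilde v_j\in V^h$ otherwise.
Hence $h_c(0;\tilde v_j)\to0$ if $c\ne j$ and $\mu'_c=\mu'_j$. In
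\eqref{eq:pa}, the terms with $c<j$ are $O(\ep^{1/2})$. It follows that
\begin{equation}\label{eq:small}
p_a(\tilde v_j)=\ep^{\mu'_j-1/2}\big(\eta_j\,p'_a(v'_j)+o(1)\big)\qquad(a<n).
\end{equation}

The limit $b_j$ of $p_n(\tilde v_j)$ is zero if $j$ is stationary. We claim
that it is non-zero otherwise. Let $\nu$ be the number of non-stationary
indices $i\le j$. For $\ep=0$ and $\kappa_{jj}=1$, the non-zero rational
function $\sum_i\kappa_{ij}p_n(v_i)/(s-\mu_i)$, summed over these indices,
vanishes at $\nu-1$ distinct points $s=\mu'_c$, by \eqref{eq:cauchy}. Its
numerator has degree at most $\nu-1$, so the coefficient of $s^{\nu-1}$ is
non-zero. This coefficient is $b_j$.

\smallskip
{\sc Step 5: conclusion.} Form the matrix with entries
$p_a(\tilde v_i)p_a(\tilde v_j)$, with rows $a=1,\dots,n$ and columns
$ij\in S$. Divide the column $ij$ by $\ep^{\mu'_i+\mu'_j-1}$, multiply the
last row by $\ep^{\mu'_k+\mu'_l-1}$, and let $\ep\to0$. By \eqref{eq:small}
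the first $n-1$ rows converge. By \eqref{eq:dF} and the choice of $x'$, their
limit has rank $n-2$ on the columns in $S'$. By (b) and (c), the last row
tends to a row whose only non-zero entry is $b_kb_l$, in the column $kl$. So
the matrix has rank $n-1$ for small $\ep>0$.

Expand a non-zero maximal minor multilinearly in the $v_i$. By \eqref{eq:dF},
we obtain for each $ij\in S$ indices $i'\le i$ and $j'\le j$ such that the
$n-1$ forms $dF_{i'j'}$ are linearly independent at $x_\ep$. Since
$\mu_{i'}+\mu_{j'}<1$, \eqref{eq:orth} shows that they all annihilate
$\sum_a\partial_a$. Therefore the $F_{i'j'}$ and $\sum_au_a$ are algebraically
independent. As $S$ is tight, Lemma~\ref{lem:vol} forces $\mu_{i'}=\mu_i$ and
$\mu_{j'}=\mu_j$, and shows that these functions generate $R_g$. If $S$ is
saturated, the pairs $i'j'$ are $n-1$ distinct elements of $S$, so $S$ is
good.
\end{proof}

\section{Case-by-case verification of Theorem~\ref{thm:poly}}\label{sec:cases}

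\subsection*{\sc Coxeter elements}
By Lemma~\ref{lem:dF}, there is a point at which all $p_a(v_1)$ are non-zero.
By \eqref{eq:orth}, the matrix $(p_a(v_j))$ is invertible. Hence
$F_{11},\dots,F_{1n}$ are algebraically independent, by \eqref{eq:dF}. Their
weights are $\mu_1+\mu_j=d_j/h$, with product $|W|/h^n$. Now apply
Proposition~\ref{prop:red} and Lemma~\ref{lem:vol}.

\subsection*{\sc Case $D(a,b)$}
Let the two negative cycles be supported on $\{1,\dots,a\}$ and
$\{a+1,\dots,n\}$. For $x\in H_g^\circ$, the action of $W$ on
$\{\pm1,\dots,\pm n\}$ defines a connected covering $C\to\mathbb P^1$ of
degree $2n$, with the involution $i\mapsto-i$. Each reflection acts as a
product of two transpositions. Over $\infty$ there are two points $P$ and $Q$,
with ramification indices $2a$ and $2b$, both fixed by the involution. By the
Riemann--Hurwitz formula, $C$ has genus $0$.

Let $z$ and $\tilde z$ be the functions on $C$ with divisors $Q-P$ and $P-Q$,
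normalised by $z\sim\la^{1/(2a)}$ on the sheet $1$ and
$\tilde z\sim\la^{1/(2b)}$ on the sheet $a+1$. They are odd under the
involution. Thus $z\tilde z$ is a constant $\kappa$, and
$$\la=z^{2a}+\sum_{j=1}^{a-1}\alpha_jz^{2a-2j}+\gamma
+\sum_{j=1}^{b-1}\beta_j\tilde z^{2b-2j}+\tilde z^{2b}.$$
The $n$ coefficients $\alpha_j,\beta_j,\kappa,\gamma$ are holomorphic functions
on $H_g^\circ$ with the weights \eqref{eq:D}. They determine the branch
points, so they are algebraically independent.

The values of $z$ on the sheets $1,\dots,n$ form a global section $y_v$ of
$\cE_x$, with $v$ independent of $x$, and likewise for $\tilde z$. The
coefficients above are polynomials in the Puiseux coefficients of $z$ and
$\tilde z$ at infinity. By Lemma~\ref{lem:sol} they extend continuously to
$H_g$, so they lie in $R_g$. The product of the numbers \eqref{eq:D} is
$n!/|\Red(g)|$, and Lemma~\ref{lem:vol} applies.

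\subsection*{\sc The exceptional classes}
We apply Lemma~\ref{lem:step} to the rows of Table~\ref{tab:2} in turn,
starting from the empty set, which is good for $A_1$. The new pair $kl$ is
printed last in $S$. The auxiliary classes have the following exponents:
\begin{gather*}
A_1:\tfrac12;\qquad A_2:\tfrac13,\tfrac23;\qquad
A_3:\tfrac14,\tfrac12,\tfrac34;\qquad B_3:\tfrac16,\tfrac12,\tfrac56;\\
D_4(a_1)=D(2,2):\tfrac14,\tfrac14,\tfrac34,\tfrac34;\qquad
D_5(a_1)=D(3,2):\tfrac16,\tfrac14,\tfrac12,\tfrac34,\tfrac56.
\end{gather*}

\begin{table}[ht]\small
\begin{tabular}{l|l|l|l|l}
$g$&$|\Red(g)|$&$g'$&$S$&stationary $j\le r$\\\hline
$A_2$&$3$&$A_1$&11&\\
$A_3$&$2^4$&$A_2$&11,12&\\
$B_3$&$3^3$&$A_2$&11,12&\\
$D_4(a_1)$&$2^6\,3$&$A_3$&11,12,22&1\\
$F_4(a_1)$&$2^3\,3^4$&$B_3$&11,12,22&1\\
$D_5(a_1)$&$2^5\,3^4$&$D_4(a_1)$&11,12,22,13&2\\
$E_6(a_1)$&$3^{10}$&$D_5(a_1)$&11,12,22,13,14&\\
$E_6(a_2)$&$2^6\,3^5\,5$&$D_5(a_1)$&11,12,22,13,23&1\\
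$E_7(a_1)$&$2\cdot7^7$&$E_6(a_1)$&11,12,22,13,14,15&\\
$E_7(a_2)$&$2^9\,3^6\,5$&$E_6(a_1)$&11,12,22,13,14,15&\\
$E_7(a_3)$&$2\cdot3^4\,5^6$&$E_6(a_2)$&11,12,22,13,23,14&2\\
$E_7(a_4)$&$2^4\,3^8\,5\cdot7$&$E_6(a_2)$&11,12,22,13,23,33&1,2\\
$E_8(a_1)$&$2^{18}\,3^5$&$E_7(a_1)$&11,12,22,13,14,15,16&\\
$E_8(a_2)$&$2^{10}\,5^7$&$E_7(a_2)$&11,12,22,13,14,15,16&\\
$E_8(a_3)$&$2^{12}\,3^6\,5\cdot7$&$E_7(a_2)$&11,12,22,13,14,15,24&1,3,5\\
$E_8(a_4)$&$2\cdot3^{13}\,5\cdot7$&$E_7(a_3)$&11,12,22,13,23,14,15&2\\
$E_8(a_5)$&$3^5\,5^7\,7$&$E_7(a_3)$&11,12,22,13,23,14,15&\\
$E_8(a_6)$&$2^3\,3^2\,5^8\,7$&$E_7(a_3)$&11,12,22,13,23,14,24&1,3\\
$E_8(a_7)$&$2^{13}\,3^6\,5\cdot7$&$E_7(a_4)$&11,12,22,13,23,33,14&2,3
\end{tabular}
\medskip
\caption{The induction.}\label{tab:2}
\end{table}

In each row, Carter's diagram \cite{Ca} for $g'$ arises from that for $g$ by
deleting a vertex. For the squares $D_4(a_1)$ and $F_4(a_1)$, any vertex will
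do. For the ladders $E_6(a_2)$ and $E_8(a_6)$, and for $E_7(a_4)$, which is a
cube with one vertex removed, we delete a vertex of valency two. In all other
rows we delete a suitable leaf. Omitting the corresponding reflection from
Carter's factorisation of $g$ gives $g=g't$, as required.

Tightness and conditions (a)--(c) are read off from the exponents. Equality in
(c) occurs only for $E_8(a_3)$. The set $S$ is saturated for every class which
occurs in the column $g'$: for $D_4(a_1)$, $E_6(a_2)$ and $E_7(a_4)$ by
inspection, and for the others because their exponents are distinct.

We illustrate the check with $E_8(a_3)$. Here
$$12\mu=(1,1,5,5,7,7,11,11),\qquad12\mu'=(1,2,5,6,7,10,11).$$
The non-stationary indices up to $r=5$ are $2$ and $4$, and (a) and (b) hold.
The numbers $12(\mu'_i+\mu'_j)$ for $ij\in S'$ are $2,3,4,6,7,8$, and the new
pair $24$ gives $8$. The tie is with the pair $15$, whose indices are
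stationary, so (c) holds. The numbers $12(\mu_i+\mu_j)$ for $ij\in S$ are
$2,2,2,6,6,8,6$. Their product is $13824=8!\cdot12^7/|\Red(g)|$, so $S$ is
tight.

For every class of Table~\ref{tab:1}, the numbers $d(\mu_i+\mu_j)$ with
$ij\in S$, together with $d$, are the degrees listed there. This completes the
proof of Theorems~\ref{thm:poly} and~\ref{thm:main}.\qed

\section{Algebraic Frobenius manifolds}\label{sec:frob}

Dubrovin conjectured that the irreducible semisimple algebraic Frobenius
manifolds with positive degrees correspond to the quasi-Coxeter classes of
finite Coxeter groups; see \cite{Di,DLM} for this formulation. Such manifolds
have been constructed for Coxeter elements \cite{Du}, for $H_3$ \cite{DM}, for
the regular classes of Weyl groups \cite{Di}, and in some further examples.
The following theorem constructs one for every class. We do not address the
converse. Formula \eqref{eq:delta} is the one predicted in \cite{DLM}.

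\begin{theorem}\label{thm:frob}
Let $g$ be a quasi-Coxeter element of an irreducible finite real reflection
group $W$, and let $v_1$ be an eigenvector with exponent $\mu_1$. A dense open
subset of $H_g$ is a semisimple Frobenius manifold with canonical coordinates
$u_a$, positive degrees $\mu_1+\mu_j$ and algebraic potential. The monodromy
of its intersection form is $W$, and the local monodromies at the $u_a$ form a
reduced factorisation of $g$. If $v_1$ lies on no reflecting hyperplane, then
\begin{equation}\label{eq:delta}
|\Red(g)|=\delta\cdot\frac{n!}{\prod_{j}(\mu_1+\mu_j)},
\end{equation}
where $\delta$ is the degree of the potential as an algebraic function of the
flat coordinates.
\end{theorem}

\begin{proof}
Put $\varphi_{aj}=p_a(v_j)/(2\mu_j)$, $G_{ij}=F_{ij}/(4\mu_i\mu_j)$ and
$\eta_{ij}=(v_i,v_j)$. Let $(\eta^{ij})$ be the inverse matrix, and put
$t^j=\sum_k\eta^{jk}G_{1k}$. By Lemma~\ref{lem:dF}, all $\varphi_{a1}$ are
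non-zero on a dense open set, and
$$\varphi_{a1}\,du_a=\sum_j\varphi_{aj}\,dt^j.$$
On this set the $t^j$ are therefore local coordinates, in which the metric
$\sum_a\varphi_{a1}^2du_a^2$ has the constant matrix $(\eta_{ij})$. Their
weights are the numbers $\mu_1+\mu_j$, in reverse order. The product with
idempotents $\partial_a$ has the unit $\partial/\partial t^1$ and the
structure constants
$$c_{ijk}=\sum_a\frac{\varphi_{ai}\varphi_{aj}\varphi_{ak}}{\varphi_{a1}}
=\frac{\partial G_{ij}}{\partial t^k}.$$
These are symmetric in $i,j,k$. Two applications of Euler's formula thus give
a homogeneous potential $\mathcal F$ with Hessian $(G_{ij})$, which is a
polynomial in the $t^j$ and $G_{ij}$. So we have a Frobenius manifold with
Euler field $\sum_au_a\partial_a$, and $\mathcal F\in R_g$ is algebraic over
$\C(t^1,\dots,t^n)$.

Let $y=y_{v_1}$. The rational function $(\partial_ay,\partial_by)$ of $\la$
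vanishes at $\infty$. It has no pole if $a\ne b$, and only the pole $u_a$ if
$a=b$. Hence, for fixed $\la$,
$$(dy,dy)=\sum_a\frac{\mu_1^2\varphi_{a1}^2}{\la-u_a}\,du_a^2.$$
The components of $y$ are thus flat coordinates of the pencil defined by the
intersection form, and their monodromy is $\rho$.

For the last assertion, let $x\in H_g$ be arbitrary. For $v$ with exponent
$\mu$, put $Mv=B^{-1}(B-1-\mu)Nv$. We claim that
\begin{equation}\label{eq:okubo}
\la y_v'-\mu y_v=y_{Mv}',
\end{equation}
where the prime again denotes $d/d\la$. The difference $\xi$ of the two sides
is $\la^BO(\la^{-2})$ at infinity, and $o(|\la-z|^{-1})$ at each branch point
$z$. So $(\xi,y_{\tilde v})$ is entire and tends to $0$, for every $\tilde v$.
It follows that $\xi=0$.

Equation \eqref{eq:okubo} determines the expansions of the $y_v$ recursively
from $N$. So $N$ separates the points of $H_g^\circ$. The field
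$\C(t^1,\dots,t^n,\mathcal F)$ is closed under differentiation, so it contains
the entries of $N$ and is the function field of $H_g$.

Finally, if all $t^j$ vanish at $x$, then $Nv_1=0$, and \eqref{eq:okubo} gives
$y=\la^{\mu_1}v_1$. The local monodromy at any $z\ne0$ then fixes $v_1$. If
$v_1$ lies on no reflecting hyperplane, this monodromy is trivial, and $x$ is
the vertex. Hence $R_g$ is a finite module of rank $\delta$ over
$\C[t^1,\dots,t^n]$, and \eqref{eq:delta} follows from \eqref{eq:growth}.
\end{proof}

\end{document}
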